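# Does the Shortest Tour Through Random Points in the Plane Have a Local Limit?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The length of the shortest traveling salesman tour through $n$ random points in the plane satisfies a classical law of large numbers and a recent central limit theorem. These results leave open whether the tour itself has limiting statistics, even a limiting distribution of edge lengths. We prove that it does. First, the optimal tour seen from a typical point converges in the local weak sense, jointly with the surrounding points, to a random doubly infinite path in a Poisson process. The convergence is almost sure, holds for every density on the square, and is uniform over all asymptotically optimal tours. Second, the distributions of edge lengths, turning angles and neighbor ranks converge. Finally, for densities bounded above and below, every normalized power sum of the edge lengths converges, and the sum of squares tends to a constant that does not depend on the density. The proof tilts the objective by the statistic of interest and converts the tilt into a small displacement of sample points.

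## 1 Introduction

The traveling salesman problem on random points is the standard example of probabilistic Euclidean optimization (Steele, 1997; Yukich, 1998). For $n$ independent uniform points in the unit square, Beardwood, Halton and Hammersley (1959) showed that the shortest tour has length $(\beta+o(1))\sqrt n$ almost surely. A typical edge therefore has length of order $n^{-1/2}$.

The total length says little about the tour at that scale. One would like to know what fraction of the edges are shorter than $un^{-1/2}$, how often a point is joined to its nearest neighbor, and whether the sum of squared edge lengths converges. These are instances of one question: does the tour, seen from a typical point, converge in distribution? Subadditivity does not answer it, because it applies only to the quantity being minimized. Locality arguments are difficult because moving one point may rearrange the tour far away.

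For the minimal spanning tree, Aldous and Steele (1992) answered the question and deduced Bland's conjecture on the sum of squared edge lengths. Their work led to the objective method (Aldous and Steele, 2004), but it relies on the greedy description of the tree. For tours, progress has concerned the optimal value and the rarity of long edges. Rhee and Talagrand (1989, 1992) proved tail bounds for both, and Su (2026) recently proved the central limit theorem for the planar tour length. To our knowledge, convergence of the edge-length distribution has remained open.

In this paper we prove that the local limit exists in the plane. We do not need to show that the tour is determined by nearby points. We show instead that two nearly optimal tours cannot have different local statistics.

### 1.1 Preview of results

Rescale the sample by $\sqrt n$. For a tour $\tau$, let $Q_\tau$ be the empirical distribution of the sample and of the tour's successive vertices, seen from a uniformly chosen vertex. Section 2 shows that for uniform points there is a single law $\nu$ such that
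$$
\sup_{\tau\text{ asymptotically optimal}}|Q_\tau(g)-\nu(g)|\to0\quad\text{almost surely}
$$
for every bounded local function $g$. Other densities give scale mixtures of $\nu$.

Section 3 derives limit laws for edge lengths, angles and neighbor ranks. It also shows that the optimal tour in the original unit square satisfies
$$
n^{p/2-1}\sum_e|e|^p\to\beta_p\int f^{1-p/2}\qquad\text{for every }p>0,
$$
when the density $f$ is bounded above and away from zero. Section 4 reviews related work, and the appendices contain the proofs.

### 1.2 Problem setup and notations

**Assumption 1.** The points $X_1,X_2,\dots$ are independent with a common density $f$ on $[0,1]^2$.

Put $\mathcal X_n=\{\sqrt nX_1,\dots,\sqrt nX_n\}$. A *tour* of a finite set $X\subset\mathbb R^2$ is a cyclic order of $X$, up to reversal. Write $|\tau|$ for its length, $T(X)$ for the minimal length, and $\operatorname{ex}(\tau)=|\tau|-T(X)$ for its *excess*. If $X$ lies in a square of side $L$, then (Few, 1955)
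$$
T(X)\le CL\sqrt{|X|}.\tag{1}
$$
Let $\mathcal T_n(\delta)$ be the set of tours of $\mathcal X_n$ with excess at most $\delta n$.

Let $\mathcal S$ be the space of pairs $(\xi,(y_j)_{j\in\mathbb Z})$, where $\xi\subset\mathbb R^2$ is locally finite and $y_j\in\mathbb R^2$. A vertex $x_0$ of a tour of $X$ and a direction of travel list the vertices as a periodic sequence $(x_j)_{j\in\mathbb Z}$. The corresponding *view* is
$$
\big(X-x_0,\ (x_j-x_0)_{j\in\mathbb Z}\big)\in\mathcal S .
$$
We let $Q_\tau$ be the empirical distribution of the $2|X|$ views. A function on $\mathcal S$ is *local* if it is bounded, Borel, and depends only on finitely many $y_j$ and on the restriction of $\xi$ to a bounded disc.

**Notations.** We write $Q(g)=\int g\,dQ$, and $B(x,R)$ is a closed disc. The vector $v^\perp$ is $v$ rotated by $\pi/2$. For a law $\nu$ on $\mathcal S$, let $\nu_f$ be the law of a sample from $\nu$ dilated by the independent factor $f(X_1)^{-1/2}$. Ties between optimizers are broken by a fixed measurable rule. The value of $C$ may vary between occurrences.

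## 2 Local convergence from near-optimality

### 2.1 A common limit for all nearly optimal tours

**Theorem 1 (Local limit).** *There is a probability measure $\nu$ on $\mathcal S$ such that, under Assumption 1 and for every local $g$, almost surely*
$$
\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\ \sup_{\tau\in\mathcal T_n(\delta)}|Q_\tau(g)-\nu_f(g)|=0.\tag{2}
$$
*The law $\nu$ is invariant under rotations and reflections. Under $\nu$, the set $\xi$ is a unit Poisson process with a point added at the origin, and $(y_j)$ is a doubly infinite self-avoiding path in $\xi$ with $y_0=0$.*

The proof is in Appendix A.

**Remark.** Keeping only the lengths $|y_{j+1}-y_j|$ gives local weak convergence of the optimal tour in the sense of Aldous and Steele (2004). By (2), the output of any algorithm with vanishing relative error has the same limit.

Our starting point is a device of Jin (2026). To study a statistic of an optimal matching, that paper adds $t$ times the statistic to the objective, so that the statistic becomes the slope of a concave optimal value. It controls the tilted value by repairing the solution after an observation is replaced. It then identifies the mean slope by differentiating in the position of a sample point and integrating by parts.

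For tours, the tilted value is
$$
V_n(t)=\min_\tau\{|\tau|/n+tQ_\tau(g)\},\tag{3}
$$
and the task is to exclude a corner at $t=0$ in the limit. In Jin's problem the tilt is, to first order, a displacement of sample points. A general statistic of a tour has no such form, since the gradient of the length at a point sees only the two edges there.

The main new step is to create the missing displacement. To detect whether a path $x_0,\dots,x_{k+1}$ belongs to the tour, we split each interior point into two twins at distance of order $h$. For a suitable direction of splitting, the order in which the twins are visited is irrelevant to first order in $h$, provided the point has the prescribed neighbors. At order $h^2$, these binary choices interact as an Ising chain. The chain carries a bit from $x_k$ to $x_1$ exactly when the whole path is present, and the bit is read by slightly moving the twins of $x_1$. Such configurations occur with positive density in a Poisson process.

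### 2.2 The dimension restriction

It remains to show that all nearly optimal tours respond alike to such displacements. We adapt the rounding argument of Aizenman and Wehr (1990). In a box of side $q$, moving points at about $uq$ random locations leaves the law contiguous to the original one, for any fixed $u$. A difference in response would change the length by order $uq$, whereas boundary effects are at most $Cq$. Since $u$ is arbitrary, the difference vanishes.

In dimension $d$ the two orders are $uq^{d/2}$ and $q^{d-1}$. The argument therefore gives nothing for $d\ge3$, and we make no claim there.

## 3 Limit laws from one local limit

The proofs for this section are in Appendix C.

### 3.1 Edge lengths, angles and neighbor ranks

**Corollary 2.** *Under Assumption 1, the following hold almost surely and uniformly over nearly optimal tours, in the sense of (2).*

1. *The empirical distribution function of the edge lengths of a tour of $\mathcal X_n$ converges uniformly to the continuous function $F(u)=\nu_f(|y_1|\le u)$.*
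2. *The fraction of turning angles in a fixed Borel set converges.*
3. *For each $j$, the fraction of ordered adjacent pairs $(x,y)$ in which $y$ is the $j$th nearest point to $x$ converges.*

*The limits in 2 and 3 do not depend on $f$.*

### 3.2 Power sums

**Theorem 3.** *Suppose Assumption 1 holds with $f$ bounded above and away from zero. For every $p>0$, the constant $\beta_p=\nu(|y_1|^p)$ is positive and finite, and the edges of the shortest tour through $X_1,\dots,X_n$ satisfy*
$$
n^{p/2-1}\sum_e|e|^p\to\beta_p\int f^{1-p/2}\quad\text{in }L^1 .
$$

The case $p=1$ identifies $\beta_1$ with the Beardwood–Halton–Hammersley constant. The case $p=2$ is the analogue of Bland's conjecture for tours.

### 3.3 Perturbed objectives

**Corollary 4.** *Under Assumption 1 and for every local $g$, the value (3) almost surely satisfies*
$$
\lim_{t\to0}\limsup_{n\to\infty}\left|\frac{V_n(t)-V_n(0)}t-\nu_f(g)\right|=0 .
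$$

## 4 Related literature

**The length of the random tour.** Steele (1997) and Yukich (1998) present the subadditive theory. It includes tours that minimize a sum of powers of edge lengths, which differs from evaluating that sum on the shortest tour as in Theorem 3. The closest recent work is Su (2026), whose boundary comparison method gives joint Gaussian limits for the planar tour length, the minimum matching and the Held–Karp bound. Those limit theorems concern optimal values, and we do not use them.

**The structure of optimizers.** Penrose and Yukich (2003) prove laws of large numbers for local statistics of stabilizing graphs. We know of no proof that the optimal tour stabilizes. Snyder and Steele (1995) bound the sum of squared edges of any optimal tour in the square by $O(\log n)$. Rhee and Talagrand (1992) bound the number of long edges for uniform points. Lemma B.1 gives a weaker tail than theirs, in a form that covers tilted optimizers. Aldous and Percus (2003) study nearly optimal tours through simulation and the cavity method.

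**Rounding by disorder.** Comparing Gaussian fluctuations with a deterministic boundary bound is the idea of Aizenman and Wehr (1990). Chatterjee (2018) and Dario, Harel and Peled (2024) give quantitative versions for spin systems. This mechanism controls the observable that couples directly to the disorder, and Proposition A.3 is a version of it. The twin construction extends its reach to all path statistics.

**Other ingredients.** The patching in Lemma A.1 goes back to Karp (1977). Lemma A.4 is an isolation argument in the spirit of Mulmuley, Vazirani and Vazirani (1987). Chains of points that transmit a binary choice appear in the hardness proof of Papadimitriou (1977), and Frieze and Pegden (2017) use rare local configurations in random instances. Our chains have vanishing cost, so they probe the tour without rearranging it.

## Discussion

The shortest planar tour has a local limit, and every asymptotically optimal tour shares it. The proof gives no useful rate and does not cover higher dimensions. It also does not decide whether the limiting path is a function of the Poisson points, or whether it visits all of them. If it misses some, Theorem 1 describes the strand through the root but not its joint law with the other strands.

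## References

- Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* 130.
- Aldous, D. and Percus, A. G. (2003). Scaling and universality in continuous length combinatorial optimization. *Proc. Natl. Acad. Sci. USA* 100.
- Aldous, D. and Steele, J. M. (1992). Asymptotics for Euclidean minimal spanning trees on random points. *Probab. Theory Related Fields* 92.
- Aldous, D. and Steele, J. M. (2004). The objective method: probabilistic combinatorial optimization and local weak convergence. In *Probability on Discrete Structures*. Springer.
- Beardwood, J., Halton, J. H. and Hammersley, J. M. (1959). The shortest path through many points. *Proc. Cambridge Philos. Soc.* 55.
- Chatterjee, S. (2018). On the decay of correlations in the random field Ising model. *Comm. Math. Phys.* 362.
- Dario, P., Harel, M. and Peled, R. (2024). Quantitative disorder effects in low-dimensional spin systems. *Comm. Math. Phys.* 405.
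- Few, L. (1955). The shortest path and the shortest road through $n$ points. *Mathematika* 2.
- Frieze, A. and Pegden, W. (2017). Separating subadditive Euclidean functionals. *Random Structures Algorithms* 51.
- Jin, Y. (2026). When does inexact matching ensure balance and inference without adjustment? arXiv preprint.
- Karp, R. M. (1977). Probabilistic analysis of partitioning algorithms for the traveling-salesman problem in the plane. *Math. Oper. Res.* 2.
- Mulmuley, K., Vazirani, U. V. and Vazirani, V. V. (1987). Matching is as easy as matrix inversion. *Combinatorica* 7.
- Papadimitriou, C. H. (1977). The Euclidean travelling salesman problem is NP-complete. *Theoret. Comput. Sci.* 4.
- Penrose, M. D. and Yukich, J. E. (2003). Weak laws of large numbers in geometric probability. *Ann. Appl. Probab.* 13.
- Rhee, W. T. and Talagrand, M. (1989). A sharp deviation inequality for the stochastic traveling salesman problem. *Ann. Probab.* 17.
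- Rhee, W. T. and Talagrand, M. (1992). On the long edges in the shortest tour through $n$ random points. *Combinatorica* 12.
- Snyder, T. L. and Steele, J. M. (1995). A priori bounds on the Euclidean traveling salesman. *SIAM J. Comput.* 24.
- Steele, J. M. (1997). *Probability Theory and Combinatorial Optimization*. SIAM.
- Su, Z.-Y. (2026). A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241.
- Yukich, J. E. (1998). *Probability Theory of Classical Euclidean Optimization Problems*. Springer.

## Appendix A: Proof of Theorem 1

The proof has five parts.

- Appendix A.1 shows that the largest and smallest values of a statistic over nearly optimal tours have limits $s^+$ and $s^-$.
- Appendix A.2 proves an inequality for statistics that measure the cost of moving points.
- Appendix A.3 realizes $s^\pm$ by tilted optimizers, which are stable under small changes of the sample.
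- Appendix A.4 uses the twin construction to prove $s^+=s^-$ for path statistics.
- Appendix A.5 constructs $\nu$.

Three supporting lemmas are proved in Appendix B.

### A.1 Extreme values of a cell statistic

Fix $r>0$ and tile the plane by the *cells* $rz+[0,r)^2$, $z\in\mathbb Z^2$. The *picture* of a tour in a cell consists of the points in the cell and the two tour neighbors of each, translated so that the cell becomes $[0,r)^2$. A *cell statistic* is a bounded Borel function $G$ of the picture that vanishes on empty cells. Let $S_G(\tau)$ be its sum over all cells.

A *$b$-block* is a square of the coarser grid of side $br$, where $b\in\mathbb N$. Given a point set $X$ and a $b$-block $A$, put
$$
M_G(A)=\max\{S_G(\tau):\ \tau\text{ a tour of }X\cap A,\ \operatorname{ex}(\tau)\le14br\}.
$$

**Lemma A.1 (Cutting).** *Let $X\subset[0,L]^2$ be finite, with no point on a grid line, and let $br\le L$. Every tour $\tau$ of $X$ satisfies*
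$$
S_G(\tau)\le\sum_AM_G(A)+C\Big\{b\operatorname{ex}(\tau)+b^{-1/2}\big(L^2+L\sqrt{|X|}\big)\Big\},\tag{4}
$$
*where the sum is over $b$-blocks and $C$ depends only on $r$ and $\|G\|_\infty$.*

Let $\eta$ be a Poisson process of intensity $\lambda\ge0$ on the plane, and let $\eta_q=\eta\cap[0,qr)^2$.

**Lemma A.2.** *For every cell statistic $G$ the following hold.*

*(a) For $X=\eta$, the variables $q^{-2}M_G([0,qr)^2)$ converge in $L^2$ to a constant $s^+_\lambda(G)$. We set $s_\lambda^-(G)=-s^+_\lambda(-G)$.*

*(b) If $\tau_q$ are tours of $\eta_q$ whose excess is bounded by a deterministic $o(q^2)$, then all limit points of $q^{-2}\mathbb ES_G(\tau_q)$ lie in $[s^-_\lambda(G),s^+_\lambda(G)]$.*

*(c) Under Assumption 1, almost surely*
$$
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\sup_{\tau\in\mathcal T_n(\delta)}\frac{S_G(\tau)}n\le r^{-2}\int_{[0,1]^2}s^+_{f(x)}(G)\,dx .
$$

*Proof.* Put $Z_q=q^{-2}M_G([0,qr)^2)$ and $\mu_\lambda(q)=\mathbb EZ_q$, so that $|Z_q|\le\|G\|_\infty$. Fix $b$. The values $M_G(A)$ on the $b$-blocks inside $[0,qr)^2$ are i.i.d. and bounded, and the partial blocks contribute $O(q)$. Thus (4) and the law of large numbers give, for tours as in (b),
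$$
q^{-2}S_G(\tau_q)\le\mu_\lambda(b)+Cb^{-1/2}+o_P(1),\tag{5}
$$
where $C$ does not depend on $b$.

This applies to the tour attaining $Z_q$. Taking expectations gives $\limsup_q\mu_\lambda(q)\le\liminf_b\mu_\lambda(b)$, so $\mu_\lambda$ has a limit $s^+$. Then (5) gives $\mathbb E(Z_q-s^+)_+\to0$. Since $\mathbb EZ_q\to s^+$ and $Z_q$ is bounded, (a) follows. Part (b) follows from (5) applied to $\pm G$.

For (c), take $X=\mathcal X_n$, fix $b$, and put $\Sigma_n=\sum_AM_G(A)$. Replacing one observation changes $\Sigma_n$ by at most $4b^2\|G\|_\infty$. The bounded differences inequality and the Borel–Cantelli lemma give $(\Sigma_n-\mathbb E\Sigma_n)/n\to0$ almost surely.

Let $x\in(0,1)^2$ be a Lebesgue point of $f$. The sample in the block containing $\sqrt nx$, translated to the origin, converges in total variation to a Poisson process of intensity $f(x)$. By bounded convergence,
$$
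\mathbb E\Sigma_n/n\to r^{-2}\int\mu_{f(x)}(b)\,dx.
$$
For $\tau\in\mathcal T_n(\delta)$ and $L=\sqrt n$, the error in (4) is at most $Cn(b\delta+b^{-1/2})$. Let $\delta\downarrow0$ and then $b\to\infty$. ∎

Until Appendix A.5 we take $\lambda=1$ and omit it. Let $P$ be the law of the points of $\eta$ in one cell.

Call $G$ *determined* if $s^+(G)=s^-(G)$. The functional $s^+$ is subadditive and positively homogeneous, so determined statistics form a vector space. Moreover, $|s^\pm(G)|\le\int\psi\,dP$ whenever $|G|\le\psi$ and $\psi$ depends only on the points of the cell. Consequently,
$$
G\text{ is determined if }|G-G_j|\le\psi_j\text{ for determined }G_j\text{ and such }\psi_j\text{ with }\textstyle\int\psi_j\,dP\to0.\tag{6}
$$

### A.2 The cost of moving points

A *switch* consists of disjoint Borel sets $E_+,E_-$ of cell configurations and a $P$-preserving involution $\iota$ of $E_+\cup E_-$ that exchanges them. We require that $\iota(\omega)$ arise from $\omega$ by moving two points within the cell, in a specified measurable way.

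For a cell $c$ with configuration in $E_+\cup E_-$, let $\Delta(c,\tau)$ be the change in the length of $\tau$ when these two points move and the cyclic order is kept. Then $D_\pm=\Delta\,\mathbf 1_{E_\pm}$ are cell statistics.

**Proposition A.3.** *Every switch satisfies $s^-(D_+)+s^-(D_-)\ge0$.*

*Proof.* Fix $u>0$, take $q>u$, and put $p=u/q$. Obtain $\eta_q'$ from $\eta_q$ by applying $\iota$ independently, with probability $p$, to each cell in $E_+$.

The cells of $\eta_q'$ are independent. Their density relative to $P$ is $1-p$ on $E_+$, is $1+p$ on $E_-$, and is $1$ elsewhere. Since $P(E_+)=P(E_-)$, the likelihood ratio of $\eta_q'$ to $\eta_q$ has second moment at most
$$
(1+p^2)^{q^2}\le e^{u^2}.\tag{7}
$$
By Bayes' formula, given $\eta'_q$, the set $\eta_q$ is obtained by applying $\iota$ independently, with probability $p/(1+p)$, to each cell in $E_-$.

For $X\subset[0,qr)^2$, let $m_\pm(X)$ be the minimum of $S_{D_\pm}$ over tours of $X$ with excess at most $14qr$. Take the tour attaining $m_+(\eta_q)$ and use its cyclic order on $\eta_q'$. Its length changes by the sum of $\Delta$ over the switched cells, up to a correction for edges that join moved points in two different switched cells. At most $4q^2$ edges can be of this kind. Each is so with conditional probability at most $p^2$, and its correction is bounded. Hence
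$$
\mathbb ET(\eta_q')\le\mathbb ET(\eta_q)+14qr+p\,\mathbb Em_+(\eta_q)+Cu^2 .
$$
The same argument in the reverse direction gives
$$
\mathbb ET(\eta_q)\le\mathbb ET(\eta_q')+14qr+\tfrac p{1+p}\,\mathbb Em_-(\eta_q')+Cu^2 .
$$

By Lemma A.2(a), $q^{-2}m_\pm(\eta_q)\to s^-(D_\pm)$ in $L^2$. By (7) and the Cauchy–Schwarz inequality, $q^{-2}\mathbb Em_-(\eta_q')\to s^-(D_-)$ as well. Add the two inequalities, divide by $pq^2=uq$, and let $q\to\infty$. This yields
$$
0\le28r/u+s^-(D_+)+s^-(D_-).
$$
Now let $u\to\infty$. ∎

### A.3 Tilted optimizers and their stability

Fix $k\ge2$ and $m\ge k+2$, a Borel set $E$ of $m$-point cell configurations, and an ordered list of $k+2$ distinct indices in $\{1,\dots,m\}$. For $\omega\in E$, number its points lexicographically and let $x_0,\dots,x_{k+1}$ be the points with these indices. The associated *path indicator* is the cell statistic
$$
G=\mathbf 1\{\omega\in E\}\,\mathbf 1\{x_0x_1,\dots,x_kx_{k+1}\text{ are edges of }\tau\}.
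$$
It depends only on the points of the cell and the edges with both ends in the cell.

Put $t=q^{-1/2}$, and let $\tau^\pm$ minimize the tilted objective
$$
\Phi^\pm(\tau)=|\tau|\mp tS_G(\tau)
$$
over tours of $\eta_q$. Comparison with a shortest tour gives $\operatorname{ex}(\tau^\pm)\le tq^2=o(q^2)$. Comparison with the tour attaining $M_G$ gives
$$
S_G(\tau^+)\ge M_G([0,qr)^2)-14qr/t,
$$
and the symmetric bound holds for $\tau^-$. By Lemma A.2,
$$
q^{-2}\,\mathbb ES_G(\tau^\pm)\to s^\pm(G).\tag{8}
$$

Call a cell *$(R,\gamma)$-rigid* for $\Phi^\pm$ if all tours within $\gamma$ of the minimum of $\Phi^\pm$ give each point of the cell the same pair of neighbors, both within distance $R$ of that point.

**Lemma A.4 (Rigidity).** *For every $\varepsilon>0$ there are $R,\gamma>0$ such that, for all large $q$ and either sign, each cell of $[0,qr)^2$ is $(R,\gamma)$-rigid for $\Phi^\pm$ with probability at least $1-\varepsilon$.*

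### A.4 Reading a path from a displacement

**Theorem A.5.** *Every path indicator is determined.*

We first construct the switch. Let $e_i$ be the unit vector from $x_i$ to $x_{i+1}$. By (6), we may assume that there is $\rho>0$ such that every $\omega\in E$ has the following two properties.

- Its points are at distance at least $\rho$ from each other and from the boundary of the cell.
- It satisfies $1+e_{i-1}\cdot e_i\ge\rho$ for $1\le i\le k$.

Put $\theta=\rho^2/(4r)$, and for $1\le i\le k$ let
$$
v_i=e_{i-1}+e_i,\qquad w_i=(-1)^iv_i^\perp .
$$
Then $2\rho\le|v_i|^2\le4$. For $1\le i<k$ define
$$
\kappa_i=\frac{(1+e_{i-1}\cdot e_i)(1+e_i\cdot e_{i+1})}{|x_{i+1}-x_i|}\ge2\theta.\tag{9}
$$
Take signs $a=(a_1,a_k)\in\{\pm1\}^2$ and $\zeta=(\zeta_1,\dots,\zeta_k)\in B(0,1)^k$. Set $\theta_1=\theta a_1$, $\theta_k=2\theta a_k$, and $\theta_i=0$ otherwise. For small $h>0$ let
$$
z_i=hw_i+h^2\theta_i\frac{v_i}{|v_i|^2}+h^3\zeta_i .\tag{10}
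$$
Let $\Gamma(\omega,a,\zeta)$ be the configuration obtained from $\omega$ by replacing each $x_i$, $1\le i\le k$, by the *twins* $x_i\pm z_i$.

For small $h$ the map $\Gamma$ is injective. The twins are the only pairs at distance below $\rho/2$, and their midpoints recover $\omega$. The condition $z_i\cdot w_i>0$ recovers $z_i$. The signs of $z_1\cdot v_1$ and $z_k\cdot v_k$ recover $a$, and (10) then gives $\zeta$.

For $\chi=\pm1$, let $E_\chi$ be the image of $\{a_1a_k=\chi\}$ under $\Gamma$. On configurations of any fixed size, $P$ is $e^{-r^2}$ times Lebesgue measure on unordered tuples. The map $\zeta_i\mapsto z_i$ has Jacobian $h^6$, and $(x_i,z_i)\mapsto(x_i+z_i,x_i-z_i)$ has Jacobian $4$. Thus, for bounded Borel $\psi$,
$$
\int_{E_\chi}\psi\,dP=K_h\int_E\mathbb E_\chi\big[\psi(\Gamma(\omega,a,\zeta))\big]\,P(d\omega),\qquad K_h=2(4\pi h^6)^k.\tag{11}
$$
Here $\mathbb E_\chi$ averages uniformly over $\zeta$ and over the two values of $a$ with $a_1a_k=\chi$.

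By (11), reversing $a_1$ defines a switch. It moves the twins of $x_1$ by $2h^2\theta/|v_1|$, so for every tour
$$
|\Delta(c,\tau)|\le Ch^2,\tag{12}
$$
with $C$ depending only on $\rho$ and $r$.

**Lemma A.6 (Readout).** *Fix $R,\gamma>0$ and a cell $c$ of $[0,qr)^2$ whose configuration $\omega$ lies in $E$. Almost surely there are $h_0>0$ and $C_0<\infty$, not depending on $q$ and depending on $\eta$ only through its points within distance $R$ of $c$, with the following property.*

*Suppose that $h<h_0$, that $t\le\gamma/(2k+4)$, and that $c$ is $(R,\gamma)$-rigid for $\Phi^\pm$. Let $\hat\tau$ minimize $\Phi^\pm$ after $\omega$ is replaced by $\Gamma(\omega,a,\zeta)$. Then*
$$
|\Delta(c,\hat\tau)-2h^2a_1\alpha|\le C_0h^3 .
$$
*Here $\alpha=\theta a_k$ if $\tau^\pm$ contains the path $x_0,\dots,x_{k+1}$. Otherwise $\alpha$ does not depend on $a$ or $\zeta$.*

*Proof of Theorem A.5.* Fix $\varepsilon>0$ and take $R,\gamma$ from Lemma A.4. Under $\mathbb E_\chi$ the sign $a_1$ has mean zero and $a_1a_k=\chi$. Whenever Lemma A.6 applies, it therefore gives
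$$
\big|\mathbb E_\chi\Delta(c,\hat\tau)-2\theta\chi h^2G(c,\tau^\pm)\big|\le C_0h^3,
$$
where $G(c,\tau^\pm)$ is the value of $G$ in the cell $c$. In all cases the left side is at most $Ch^2$, by (12).

The probability that $h_0\le h$ or $C_0h>\varepsilon$ tends to zero with $h$. By translation invariance it does not depend on $c$ or $q$. Fix $h$ so small that this probability is at most $\varepsilon$.

Apply (11) in each cell, conditionally on the points outside that cell, and sum over cells. Using Lemma A.4, we obtain for all large $q$
$$
\big|\mathbb ES_{D_\chi}(\tau^\pm)-2\theta\chi K_hh^2\,\mathbb ES_G(\tau^\pm)\big|\le C\varepsilon K_hh^2q^2,
$$
with $C$ independent of $\varepsilon$ and $h$. Use this for $D_+$ with $\tau^-$, and for $D_-$ with $\tau^+$. Proposition A.3, Lemma A.2(b) and (8) give
$$
0\le s^-(D_+)+s^-(D_-)\le2K_hh^2\big\{\theta s^-(G)-\theta s^+(G)+C\varepsilon\big\}.
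$$
Hence $s^+(G)-s^-(G)\le C\varepsilon/\theta$. Since $\varepsilon$ is arbitrary, $G$ is determined. ∎

### A.5 Completing the proof of Theorem 1

Dilation by $\sqrt\lambda$ turns intensity $\lambda>0$ and cell side $r$ into intensity $1$ and cell side $r\sqrt\lambda$. It respects the definition of $M_G$. Since $r$ was arbitrary, Theorem A.5 holds at every intensity.

Let $g$ depend on $\xi\cap B(0,R)$ and on $y_{-J},\dots,y_J$, where $J\ge2$. For $N\in\mathbb N$, define a cell statistic $G_{r,N}$ as follows. It vanishes if the cell has more than $N$ points. Otherwise it is one half of the sum of $g$ over the views for which $B(x_0,R)$ lies in the cell and $x_{-J},\dots,x_J$ are distinct points of the cell.

This is a finite sum of path indicators multiplied by bounded Borel functions of the cell's points. It is therefore a uniform limit of linear combinations of path indicators, and it is determined. Write $s_\lambda(G_{r,N})$ for the common value. By Lemma A.2(c) applied to $\pm G_{r,N}$,
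$$
\frac{S_{G_{r,N}}(\tau)}n\to r^{-2}\int s_{f(x)}(G_{r,N})\,dx\quad\text{in the sense of (2).}\tag{13}
$$

Take $r>\max(R^2,4)$ and $n>2J$. Then $|nQ_\tau(g)-S_{G_{r,N}}(\tau)|$ is at most $\|g\|_\infty$ times the number of points of the following three kinds:

1. points in cells with more than $N$ points;
2. points within distance $\sqrt r$ of the boundary of their cell;
3. points whose $2J$ surrounding edges have total length greater than $\sqrt r$.

By (1), for $\delta\le1$ there are at most $2J|\tau|/\sqrt r\le Cn/\sqrt r$ points of the third kind. The points of neither of the first two kinds are counted by a cell statistic that does not involve the tour. By Lemma A.2(c), their proportion tends almost surely to
$$
(1-2/\sqrt r)^2\int f(x)\,\mathbb P\{\operatorname{Poisson}(r^2f(x))<N\}\,dx .
$$
This tends to one as $N\to\infty$ and then $r\to\infty$. So (13) approximates $Q_\tau(g)$ arbitrarily well, and $Q_\tau(g)$ converges in the sense of (2) to the constant
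$$
\Lambda_f(g)=\lim_{r\to\infty}\lim_{N\to\infty}r^{-2}\int s_{f(x)}(G_{r,N})\,dx .
$$
The inner limit exists because $|G_{r,N'}-G_{r,N}|\le\|g\|_\infty|\omega|\mathbf 1\{|\omega|>N\}$ for $N'>N$. The outer one exists by the Cauchy criterion and the approximation just proved.

Write $\Lambda$ for the case $f\equiv1$, and put $g_\lambda(\cdot)=g(\lambda^{-1/2}\,\cdot)$. By dilation, $r^{-2}s_\lambda(G_{r,N})$ has iterated limit $\lambda\Lambda(g_\lambda)$. It is bounded in absolute value by $\lambda\|g\|_\infty$. Dominated convergence gives
$$
\Lambda_f(g)=\int_{\{f>0\}}f(x)\Lambda(g_{f(x)})\,dx.\tag{14}
$$

For the optimal tours $\tau_n$ of uniform samples, $\mathbb EQ_{\tau_n}(g)\to\Lambda(g)$ for every local $g$. A setwise limit of probability measures on a fixed $\sigma$-field is a probability measure, by Nikodym's theorem. Hence $\Lambda$ defines consistent laws for $(\xi\cap B(0,J),y_{-J},\dots,y_J)$, $J\ge2$. Kolmogorov's extension theorem gives $\nu$ with $\nu(g)=\Lambda(g)$. Now (14) reads $\Lambda_f(g)=\nu_f(g)$, which proves (2).

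The law of $\xi$ follows from the Poisson approximation of the uniform sample around one of its points. The local events $\{y_0=0\}$, $\{y_i\ne y_j\}$ for $i\neq j$, and $\{y_j\in\xi\text{ or }|y_j|>R\}$ have $Q_\tau$-probability one for large $n$. They therefore have $\nu$-probability one.

Finally, take $f$ uniform on the inscribed disc. The law of the sample is invariant under isometries of the disc, so $\nu_f$ is invariant under rotations and reflections. In this case $\nu_f$ is a dilate of $\nu$. ∎

## Appendix B: Proofs of supporting lemmas

### B.1 Proof of Lemma A.1

Put $\ell=br$. Suppose a positive even number of points, counted with multiplicity, are marked on the boundary of a block. Take the boundary arcs between consecutive marks and double every second arc, choosing the shorter of the two alternating families. This *patch* is a connected multigraph of length at most $6\ell$ in which every mark has degree three. Let $|\tau|_A$ be the length of the part of $\tau$ in the interior of the block $A$.

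*Restricting the tour.* Suppose $A$ contains some but not all points of $X$. Prolong each maximal run of consecutive vertices in $A$ along the tour until it meets $\partial A$. Add the patch on the resulting endpoints. The multigraph obtained is connected with even degrees, and each point of $X\cap A$ has degree two. Follow an Euler circuit and skip the marks. This gives a tour $\tau_A$ of $X\cap A$ with
$$
|\tau_A|\le|\tau|_A+6\ell ,
$$
in which every point with both neighbors in $A$ keeps them. If $A$ contains all or none of $X$, take $\tau_A=\tau$ or the empty tour.

*Most restrictions are nearly optimal.* Call $A$ *bad* if $|\tau|_A>T(X\cap A)+8\ell$. We treat the bad blocks one at a time, maintaining a closed polygonal curve through $X$.

For a bad block $A$, erase the part of the curve in its interior. Add the patch on the endpoints of the remaining arcs. If $X\cap A\neq\emptyset$, also add a shortest tour of $X\cap A$ and a doubled segment of length at most $\ell/2$ joining it to the patch. If no arc remains, use that shortest tour alone.

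An Euler circuit gives a new closed curve through $X$. It is shorter by at least $\ell$, and its length in the interior of every other block is unchanged. So there are at most $\operatorname{ex}(\tau)/\ell$ bad blocks. Every other block has $\operatorname{ex}(\tau_A)\le14\ell$, and therefore
$$
\sum_AS_G(\tau_A)\le\sum_AM_G(A)+2b^2\|G\|_\infty\operatorname{ex}(\tau)/\ell .
$$

*Comparing pictures.* The pictures of $\tau$ and $\tau_A$ differ only in cells that contain an endpoint of an edge leaving $A$. Among the blocks meeting $[0,L]^2$, at most $Cb^{-1/2}L^2$ cells lie within distance $r\sqrt b$ of the boundary of their block. Every other affected cell contains an endpoint of an edge longer than $r\sqrt b$, so there are at most $2|\tau|/(r\sqrt b)$ of them. By (1), $|\tau|\le\operatorname{ex}(\tau)+CL\sqrt{|X|}$, and (4) follows. ∎

### B.2 Long edges

Call a tour *$\gamma$-stable* if no exchange of at most three edges shortens it by more than $\gamma$.

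**Lemma B.1.** *There is a universal $\gamma_0>0$ with the following property. Let $X$ be a unit Poisson process on $[0,L]^2$, or let $X=\mathcal X_n$ and $L=\sqrt n$ with $f$ bounded above and away from zero. For large $L$, every cell $c$ and every $R>0$,*
$$
\mathbb P\{\text{some }\gamma_0\text{-stable tour has an edge of length}\ge R\text{ at a point of }c\}\le Ce^{-R/C}.
$$
*The constant depends only on $r$ and the bounds on $f$.*

*Proof.* Call a disc $B(y,6)$ *good* if it contains exactly $13$ points, all in $B(y,1)$, and any three distinct points $a,v,a'$ among them satisfy
$$
|a-v|+|v-a'|-|a-a'|\ge3\gamma_0 .
$$
Choose $\gamma_0\le1$ so small that a disc is good with positive probability for a unit Poisson process. For Poisson intensities between two positive constants, this probability is at least some $p_0>0$.

Orient a $\gamma_0$-stable tour. Suppose that $a,b\in B(y,1)$ have outgoing edges $aa'$ and $bb'$, both longer than $5$, whose directions differ by at most $\pi/3$. Then $|a'-b'|\le2+\max(|a'-a|,|b'-b|)$. Replacing these edges by $ab$ and $a'b'$ gives a tour that is shorter by more than $1$, which is impossible. So at most six points of $B(y,1)$ have an outgoing edge longer than $5$. The same holds for incoming edges.

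A good disc therefore contains a point $v$ with both neighbors in the disc, and skipping $v$ saves at least $3\gamma_0$.

Now let $xz$ be an edge of length at least $R$, and let $z'$ be its point at distance $R$ from $x$. If $v$ is within distance $12$ of the middle third of $[x,z']$, then for large $R$
$$
|x-v|+|v-z|-|x-z|\le|x-v|+|v-z'|-R\le C/R\le\gamma_0 .
$$
Moving $v$ into the edge $xz$ exchanges three edges and saves at least $2\gamma_0$. This contradicts stability.

Group the segments $[x,z']\subset[0,L]^2$ of length $R$ with $x\in c$ according to the unit squares containing their endpoints. There are at most $CR$ groups. In each, fix one segment and place $\lfloor R/100\rfloor$ centers along its middle third, at spacing $33$. Shift each center by less than $9$ so that its disc of radius $6$ lies in $[0,L]^2$. These discs are disjoint. If one of them is good, no segment of the group is the initial part of an edge of a $\gamma_0$-stable tour. In the Poisson case, a union bound gives $CR(1-p_0)^{\lfloor R/100\rfloor}$.

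For $\mathcal X_n$ we may assume $R\le\sqrt{2n}$. The discs of one group then contain on average $\mu\le C\sqrt n\le n/2$ points. On their union, the density of the sample relative to its Poissonized version, at a configuration of $j$ points, is
$$
\mathbb P\{\operatorname{Poisson}(n-\mu)=n-j\}\big/\mathbb P\{\operatorname{Poisson}(n)=n\}\le C .
$$
The same bound follows. Small $R$ are covered by enlarging $C$. ∎

### B.3 Proof of Lemma A.4

Take $\gamma\le\gamma_0/7$ and $q$ so large that $t\le\gamma$. An exchange of at most three edges changes $S_G$ by at most six. So every tour within $\gamma$ of the minimum of $\Phi^\pm$ is $\gamma_0$-stable. By Lemma B.1 we can fix $R$, independently of $\gamma$, such that with probability at least $1-\varepsilon/2$ all edges of all such tours at points of $c$ are shorter than $R$.

It remains to bound the expected number of points of $c$ that receive two different neighbor pairs, both within distance $R$. By the Mecke formula, this is the expected area of the set of $x\in c$ that have this property in $\eta_q\cup\{x\}$.

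Tours of $\eta_q\cup\{x\}$ in which $x$ has neighbors $y,z$ correspond to Hamiltonian paths of $\eta_q$ from $y$ to $z$. The value of $G$ in cells other than $c$ depends only on this path. Hence the minimum of $\Phi^\pm$ over these tours is within $t$ of
$$
W_{yz}+|x-y|+|x-z|,
$$
where $W_{yz}$ does not depend on $x$. If two different pairs $\{y,z\}$ and $\{y',z'\}$ both occur, then
$$
\varphi(x)=|x-y|+|x-z|-|x-y'|-|x-z'|
$$
is within $3\gamma$ of $W_{y'z'}-W_{yz}$. The expected area is therefore at most
$$
\mathbb E\min\Big\{r^2,\ \sum\ \sup_{w\in\mathbb R}\operatorname{area}\{x\in c:|\varphi(x)-w|\le3\gamma\}\Big\},\tag{15}
$$
where the finite sum is over two different pairs of points of $\eta$ within distance $R$ of $c$.

Each $\varphi$ is real analytic on the complement of at most four points, which is connected. It is not constant, since it fails to be differentiable at a point lying in exactly one pair. Its level sets are thus null, and the image of area measure on $c$ under $\varphi$ has no atoms. So each supremum in (15) tends to zero with $\gamma$.

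By bounded convergence, (15) is at most $\varepsilon/2$ for small $\gamma$. It does not depend on $c$ or $q$. ∎

### B.4 Proof of Lemma A.6

*The twins are adjacent.* A *projection* of $\hat\tau$ is obtained by skipping one twin in each pair and moving the other to the midpoint. It is a tour of $\eta_q$. Projection increases the length by at most $Ch$ and changes $S_G$ by at most $k+1$. Conversely, splitting the points of $\tau^\pm$ increases its length by at most $Ch$ and changes $S_G$ by at most one.

For small $h$, every projection is therefore within $Ch+(k+2)t\le\gamma$ of the minimum of $\Phi^\pm$. By rigidity, all projections give each $x_i$ the same neighbors as $\tau^\pm$ does.

Suppose the twins of $x_i$ are not adjacent in $\hat\tau$. They cut it into two nonempty arcs, one of which contains $x_0$. Project the other pairs so that some vertex of the second arc survives. The twins of $x_i$ are then nonadjacent in a cycle with at least $k+3\ge5$ vertices, so their neighbor pairs differ. Keeping one twin or the other gives two projections that disagree at $x_i$, a contradiction.

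Thus $\hat\tau$ arises from a tour $\tau_0$ of $\eta_q$ by choosing an order within each pair of twins. The tours $\tau_0$ and $\tau^\pm$ have the same edges at $x_1,\dots,x_k$. The orders chosen by $\hat\tau$ minimize its length, since they do not affect $S_G$: the cell $c$ now has $m+k$ points, and edges inside other cells are unchanged.

*Expanding the length.* Label the neighbors of $x_i$ in $\tau_0$ as $x_i^-$ and $x_i^+$. Take $x_i^-=x_{i-1}$ whenever $x_{i-1}$ is one of them, and use lexicographic order otherwise. Encode the order of the twins by $\sigma_i=\pm1$, where $x_i+\sigma_iz_i$ is the twin on the side of $x_i^+$. Put
$$
u_i=\frac{x_i^+-x_i}{|x_i^+-x_i|}-\frac{x_i^--x_i}{|x_i^--x_i|}.
$$
For a unit vector $e$ and $l>0$, Taylor's formula gives
$$
|le+z|=l+e\cdot z+\frac{(e^\perp\cdot z)^2}{2l}+O(|z|^3).
$$
Also $|z_i|=h|w_i|+O(h^3)$, because $v_i\perp w_i$. The tour with orders $\sigma$ therefore has length
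$$
|\tau_0|+2h\sum_i|w_i|-\sum_i\sigma_i\,z_i\cdot u_i+h^2H(\sigma)+O(h^3).\tag{16}
$$
Here $H$ does not depend on $a$ or $\zeta$. It is a sum over the edges of $\tau_0$ at split points, and an edge with only one split endpoint contributes a constant. The remainder is uniform in $a$, $\zeta$ and the finitely many choices of neighbors within distance $R$.

Call $i$ *free* if $\{x_i^-,x_i^+\}=\{x_{i-1},x_{i+1}\}$. All of $1,\dots,k$ are free exactly when $\tau^\pm$ contains the path. If $i$ is free, then $u_i=v_i$, so its linear term in (16) is $-h^2\theta_i\sigma_i+O(h^3)$. If moreover $i<k$, the edge $x_ix_{i+1}$ contributes to $H$ the amount
$$
\frac{\{e_i^\perp\cdot(\sigma_iw_i+\sigma_{i+1}w_{i+1})\}^2}{2|x_{i+1}-x_i|}=\text{constant}-\kappa_i\sigma_i\sigma_{i+1}.
$$

If $i$ is not free, then almost surely $w_i\cdot u_i\ne0$. To see this, let $\phi,\phi'$ be the angles of the directions from $x_i$ to $x_{i-1},x_{i+1}$, and let $\psi,\psi'$ be those to $x_i^-,x_i^+$. The vectors $v_i$ and $u_i$ are chords of the unit circle, almost surely nonzero. They are parallel only if $\phi+\phi'\equiv\psi+\psi'\pmod{2\pi}$. Almost surely this holds for no point of $\eta$ and no two different pairs of other points.

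So for small $h$, each non-free order is fixed by the term of order $h$ in (16):
$$
\sigma_i=\operatorname{sign}(w_i\cdot u_i).
$$
This value does not depend on $a$ or $\zeta$.

*The order at $x_1$.* Suppose all indices are free. Up to a constant and $O(h^3)$, (16) equals $h^2$ times
$$
-\theta a_1\sigma_1-2\theta a_k\sigma_k-\sum_{i<k}\kappa_i\sigma_i\sigma_{i+1}.
$$
By (9), the choice $\sigma\equiv a_k$ beats every other choice by at least $2\theta$. Hence $\sigma_1=a_k$ for small $h$.

Otherwise let $j$ be the first non-free index. If $j>1$, the terms of (16) that involve $\sigma_1,\dots,\sigma_{j-1}$ equal, up to $O(h^3)$, $h^2$ times
$$
-\theta a_1\sigma_1-\sum_{i<j}\kappa_i\sigma_i\sigma_{i+1}.
$$
By (9), the choice $\sigma_1=\dots=\sigma_j$ again wins by at least $2\theta$. For every $j$, then, $\sigma_1$ does not depend on $a$ or $\zeta$.

*The switch.* Reversing $a_1$ changes $z_1$ by $-2h^2\theta a_1v_1/|v_1|^2$ and keeps $\sigma$. By (16),
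$$
\Delta(c,\hat\tau)=2h^2a_1\alpha+O(h^3),\qquad\alpha=\theta\sigma_1\frac{v_1\cdot u_1}{|v_1|^2}.
$$
If the path is present, then $u_1=v_1$ and $\alpha=\theta a_k$. Otherwise $\alpha$ does not depend on $a$ or $\zeta$. All thresholds on $h$ and all remainders depend only on the fixed parameters and the points within distance $R$ of $c$. ∎

## Appendix C: Proofs for Section 3

*Proof of Corollary 2.* Under $\nu$, the point $y_1$ belongs to the Poisson process $\xi\setminus\{0\}$, so it lies in a given null set with probability zero. Hence $F$ is continuous. Theorem 1 gives convergence at every rational $u$, and monotonicity makes it uniform.

The indicator in part 2 is local. The indicator in part 3 becomes local when multiplied by $\mathbf 1\{|y_1|\le R\}$. For $\delta\le1$, the resulting error is at most $|\tau|/(nR)\le C/R$ by (1). Both indicators are invariant under dilation, so their limits do not depend on $f$. ∎

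*Proof of Theorem 3.* Let $\tau_n$ be the shortest tour of $\mathcal X_n$. The normalized power sum equals $Q_{\tau_n}(|y_1|^p)$. Take $r=1$, and let $R_c$ be the length of the longest edge at a point of the cell $c$. Since $\tau_n$ is $\gamma_0$-stable, Lemma B.1 bounds every moment of $R_c$. By the Cauchy–Schwarz inequality, for large $n$,
$$
\mathbb EQ_{\tau_n}(|y_1|^{p+1})\le\frac1n\sum_c\big(\mathbb E|\mathcal X_n\cap c|^2\big)^{1/2}\big(\mathbb ER_c^{2p+2}\big)^{1/2}\le C .
$$
Replacing $|y_1|^p$ by $\min(|y_1|,R)^p$ thus causes an $L^1$ error of at most $C/R$. The truncated average converges in $L^1$, by Theorem 1 and bounded convergence. Letting $R\to\infty$ shows that $\nu_f(|y_1|^p)=\beta_p\int f^{1-p/2}$ is finite and is the limit. It is positive because $y_1\ne0$. ∎

*Proof of Corollary 4.* Let $\tau_t$ attain $V_n(t)$. Evaluating each of the two objectives at the other's optimizer shows that $\{V_n(t)-V_n(0)\}/t$ lies between $Q_{\tau_t}(g)$ and $Q_{\tau_0}(g)$. Both tours belong to $\mathcal T_n(2|t|\,\|g\|_\infty)$, so (2) applies. ∎
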